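\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\n{\mathfrak n}
\def\dist{\mathrm{dist}}
\def\Id{\mathrm{Id}}
\def\Ad{\mathrm{Ad}}
\def\e{\epsilon}
\def\bT{\mathbf T}
\def\bS{\mathbf S}

\begin{document}

\title[Stable ergodicity of affine diffeomorphisms]
{Holonomies and stable ergodicity of affine diffeomorphisms of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in a connected Lie group $G$. We show that an affine diffeomorphism of $G/\Gamma$ is stably ergodic if and only if it has the Kolmogorov property and its action on the abelianized Lie algebra has no root of unity as an eigenvalue. Pugh and Shub asked whether the first condition alone is enough. It is enough for semisimple and for solvable groups, but not in general. The proof uses weights of $su$-cycles to construct almost isometric center holonomies at all scales.
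\end{abstract}

\maketitle

\section{Introduction}

Algebraic systems are the basic examples in the study of stable ergodicity. Their own ergodic properties are understood through representation theory, but that tool is lost under a nonlinear perturbation. In this paper we find all affine maps of compact quotients of Lie groups by lattices whose ergodicity survives such perturbations.

\begin{definition}
Let $G$ be a connected Lie group of positive dimension and let $\Gamma\subset G$ be a discrete cocompact subgroup. An {\em affine diffeomorphism} of $M=G/\Gamma$ is a map
$$f_0(x\Gamma)=a\,\Phi(x)\,\Gamma,$$
where $a\in G$ and $\Phi$ is an automorphism of $G$ with $\Phi(\Gamma)=\Gamma$.
\end{definition}

Such a map preserves the Haar probability measure $\mu$ on $M$. Examples are time-one maps of homogeneous flows and automorphisms of nilmanifolds.

\begin{definition}
The map $f_0$ is {\em stably ergodic} if every $\mu$-preserving $C^2$ diffeomorphism sufficiently $C^2$ close to it is ergodic.
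\end{definition}

Anosov diffeomorphisms are stably ergodic. The first non-hyperbolic example, found by Grayson, Pugh, and Shub \cite{GPS}, was affine: the time-one map of the geodesic flow of a hyperbolic surface. Pugh and Shub then proved stable ergodicity for all accessible affine diffeomorphisms \cite{PS00}. Starkov showed that an affine diffeomorphism stays ergodic under all small left translations exactly when it has the Kolmogorov property \cite[Appendix]{PS04}. Pugh and Shub asked whether this necessary condition for stable ergodicity is also sufficient, see \cite{PS04}. The abelian case of the question goes back to \cite{HPS}.

The difficulty lies in the maps which have the Kolmogorov property but are not accessible. Their accessibility classes are dense submanifolds of positive codimension, and density is not an open condition. The published results for such maps that we know of concern toral automorphisms with two-dimensional center. Rodriguez Hertz \cite{RH} treated the pseudo-Anosov ones, and Argentieri and Ulliana \cite{AU} recently removed this algebraic assumption, working in the $C^{22}$ topology. Both proofs use plane topology and KAM theory. They do not apply, for instance, to a diagonal translation in one factor of an irreducible quotient of $SL(2,\R)\times SL(2,\R)$. When $G$ has compact factors, the problem is close to stable ergodicity of dense groups of isometries, which Dolgopyat and Krikorian \cite{DK} proved for even-dimensional spheres, also by a KAM method.

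We answer the question for every $G$ and every cocompact lattice $\Gamma$. Let $\g$ be the Lie algebra of $G$. By Corollary \ref{classification}, {\em $f_0$ is stably ergodic if and only if it has the Kolmogorov property and no eigenvalue of $\Phi$ on $\g/[\g,\g]$ is a root of unity.} The second condition is vacuous for semisimple groups and follows from the first for solvable groups. For these two classes the answer is therefore positive, with no restriction on the center dimension. In general it is negative, already in dimension four. The setting of \cite{PS04} also allows non-discrete isotropy groups, which we do not consider.

Our starting point is the work of Kalinin and Sadovskaya \cite{KS}, which builds on \cite{KK}. They attach a weight to each $su$-cycle by composing holonomies, and show that if all these weights are trivial, then transport along $su$-paths defines a transfer function. We use an approximate version of this construction, in which a weight is the small center displacement along an almost closed $su$-path. A character which is almost trivial on all weights gives local transfer functions, and hence an almost closed invariant $1$-form. The eigenvalue condition excludes such characters. By duality, short sums of weights then fill a much finer net, and we can pass to the next scale. Refining nets in this way is modeled on the Solovay--Kitaev theorem \cite{Ki}. We use neither KAM theory nor a description of the accessibility classes of the perturbation.

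Section 2 contains background and notation. The results on center holonomies are stated in Section 3 and those on stable ergodicity in Section 4. All proofs are collected in Section 5.

\section{Preliminaries}

\subsection{Partial hyperbolicity and accessibility.}
We follow the terminology of \cite{BW,Pe}. A partially hyperbolic diffeomorphism $f$ has an invariant splitting $E^s\oplus E^c\oplus E^u$, and $E^s$, $E^u$ are tangent to foliations $W^s$, $W^u$. An {\em $su$-path} consists of finitely many {\em legs}, each contained in a leaf of $W^s$ or $W^u$. The endpoints of all $su$-paths starting at $x$ form the {\em accessibility class} of $x$. The map is {\em essentially accessible} if every measurable union of accessibility classes has zero or full volume.

\begin{theorem}[{\cite[Theorem 0.1]{BW}}]\label{BW}
A $C^2$ volume-preserving partially hyperbolic diffeomorphism which is center bunched and essentially accessible is ergodic and has the Kolmogorov property.
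\end{theorem}

\subsection{Affine diffeomorphisms.}
Passing to the universal cover, we assume that $G$ is simply connected. We identify $TM$ with $M\times\g$ using right-invariant vector fields. An inner product on $\g$ then gives a metric on $M$, and $Df_0$ becomes the automorphism $A=\Ad(a)\circ D\Phi$ of $\g$. Let
$$\g=\g^s\oplus\g^c\oplus\g^u$$
be the splitting according to the eigenvalues of $A$ of modulus less than, equal to, and greater than $1$. The subgroup $H$ generated by $\exp\g^s$ and $\exp\g^u$ is normal, and its orbits are the accessibility classes of $f_0$ \cite{PS00}. We consider two conditions.
\begin{itemize}
\item[(K)] $H\Gamma$ is dense in $G$.
\item[(R)] No eigenvalue of $A$ on $\g/[\g,\g]$ is a root of unity.
\end{itemize}
The maps $A$ and $D\Phi$ agree on $\g/[\g,\g]$. Since $H$ is normal, (K) means that every $H$-orbit in $M$ is dense. As $|\det A|=1$, it implies that $\g^s$ and $\g^u$ are nonzero.

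\begin{theorem}[{Dani \cite{Da}, Starkov \cite[Appendix]{PS04}}]\label{Starkov}
The following are equivalent: condition {\em (K)}; the Kolmogorov property of $f_0$; ergodicity of $x\mapsto bf_0(x)$ for all $b$ in a neighborhood of the identity in $G$.
\end{theorem}

\subsection{Standing assumptions and notation.}\label{standing}
Except in Corollaries \ref{classification} and \ref{classes}, we assume (K). We write
$$V=\g^c,\qquad d=\dim V,\qquad V_0=V\cap[\g,\g].$$
When center leaves are discussed, $d\ge1$ and $f$ is a $C^2$ diffeomorphism which is $C^2$ close to $f_0$. It need not preserve volume. Constants $C$ and those implied by $O(\cdot)$ are uniform in a neighborhood of $f_0$.

We use the following standard facts, see \cite[\S7]{HPS}, \cite{PS97}, and \cite{Pe}. The map $f$ is partially hyperbolic and center bunched. Its invariant bundles are uniformly H\"older and converge to $\g^s,\g^c,\g^u$ as $f\to f_0$. Since the center foliation of $f_0$ is smooth, $f$ is dynamically coherent: there are invariant foliations $W^c$, $W^{cs}$, $W^{cu}$, and the last two are subfoliated by $W^c$ and by $W^s$, $W^u$ respectively. By transversality,
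\begin{itemize}
\item[(P)] two points at a small distance $\delta$ are joined by a stable, an unstable, and a center path, in this order, each of length at most $C\delta$.
\end{itemize}

Let $\omega:\g\to V$ be the projection along $\g^s\oplus\g^u$, viewed also as a $V$-valued $1$-form on $M$. It identifies each $E^c(x)$ with $V$. This gives a metric $\dist_c$ on the center leaves, with closed balls $B^c(x,r)$. A {\em center map} is a $C^1$ map $g$ from a center ball to a center leaf. Its derivative $Dg(x)$ is regarded as an operator on $V$.

For nearby points $x$ and $y=\exp(X)x$ we write $y-x=\omega(X)\in V$. Then $y\mapsto y-x$ is a chart on the local center leaf of $x$, with derivative $\Id+O(\dist(x,y))$. Also $x-y=-(y-x)$ and
\begin{equation}\label{add}
z-x=(z-y)+(y-x)+O(\dist(x,y)\,\dist(y,z)).
\end{equation}
The integral of $\omega$ over a path of length $\delta$ from $x$ to $y$ is $y-x+O(\delta^2)$. Hence, if $\|Dg\|\le\Lambda$ and $\|Dg-Dg(x)\|\le\kappa$ on $B^c(x,\delta)$, with $\Lambda\ge1$ and $\Lambda\delta$ small, then on this ball
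\begin{equation}\label{taylor}
g(y)-g(x)=Dg(x)(y-x)+O(\kappa\delta+\Lambda^2\delta^2).
\end{equation}

A {\em polygon} is a finite concatenation of paths $s\mapsto\exp(sX_i)x_i$, $0\le s\le1$, with $X_i\in\g^s\cup\g^c\cup\g^u$. We obtain an {\em $f$-copy} of it by starting at the same point and replacing each side by a curve in the corresponding leaf of $f$ whose velocity projects to $X_i$. Such curves exist by Peano's theorem. The $f$-copies converge uniformly to the polygon as $f\to f_0$.

\section{Center holonomies}

If $y$ lies in the local stable leaf of $x$, sliding along $W^s$ inside $W^{cs}(x)$ defines a holonomy $h_{x,y}$ from a neighborhood of $x$ in $W^c(x)$ to $W^c(y)$. Unstable holonomies are defined in the same way. The derivative of $h_{x,y}$ is the standard holonomy, in the sense of \cite{KS}, of the cocycle $Df|_{E^c}$. Regularity results of the following kind are known, see \cite{PSW,Br} and \cite[Theorem 3.5]{KS}. We include a proof because we need the constants to be small.

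\begin{proposition}\label{holonomy}
There exist $\alpha\in(0,1)$ and $\rho>0$ such that for every $c>0$ and all $f$ sufficiently close to $f_0$ the following holds. If $x$ and $y$ are joined by a stable or unstable leg of length $\delta\le\rho$, then $h=h_{x,y}$ is a center map on $B^c(x,\rho)$, and
$$\|Dh(x)-\Id\|\le c\,\delta^\alpha,\qquad \|Dh(z)-Dh(z')\|\le c\,\dist_c(z,z')^\alpha .$$
\end{proposition}

We fix this $\alpha$ for the rest of the paper.

\begin{definition}
A center map $g$ is {\em admissible} if $g(z)$ lies in the accessibility class of $z$ for all $z$. It has {\em scale} $\ell\le\rho$ at $x$ if it is defined on $B^c(x,\ell)$ and on this ball
$$\|Dg(z)-Dg(z')\|\le\left(\dist_c(z,z')/\ell\right)^\alpha.$$
Given an exponent $J>1$, we say that $f$ has {\em property $\bT(L,\e)$} if for all $x,y\in M$ there is an admissible map $g$ of scale $1/L$ at $x$ with
$$g(x)\in B^c(y,L^{-J})\quad\text{and}\quad\|Dg(x)-\Id\|\le\e.$$
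\end{definition}

For a fixed $L$, this property holds near $f_0$ by (K) and continuity. The point of the next theorem is that one neighborhood works for arbitrarily large $L$.

\begin{theorem}\label{transport}
Suppose that $f_0$ satisfies {\em (K)} and {\em (R)}. There is $J>1$ with the following property. For every $\e>0$ there are $L_0>1$ and a $C^2$ neighborhood of $f_0$ in which every diffeomorphism satisfies $\bT(L_0^{2^i},\e)$ for all $i\ge0$.
\end{theorem}

The maps in the theorem come from $su$-paths whose number of legs is not bounded, and $f$ may have nonzero center exponents. Thus the bound on $Dg$ depends on a suitable choice of the paths.

\section{Stable ergodicity}

We begin with the sufficient condition.

\begin{theorem}\label{stable}
Suppose that an affine diffeomorphism $f_0$ satisfies {\em (K)} and {\em (R)}. Then every $C^2$ diffeomorphism $f$ sufficiently $C^2$ close to $f_0$ is essentially accessible, and all its accessibility classes are dense. If $f$ preserves a smooth volume, then it is ergodic and has the Kolmogorov property.
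\end{theorem}

Without (R), ergodicity can be destroyed in any smooth topology.

\begin{theorem}\label{unstable}
Suppose that $f_0$ satisfies {\em (K)} but not {\em (R)}. Then $f_0$ is a $C^\infty$ limit of $\mu$-preserving diffeomorphisms which have non-constant continuous invariant functions.
\end{theorem}

If (K) fails, then Theorem \ref{Starkov} gives non-ergodic affine maps arbitrarily close to $f_0$. The three statements together yield the classification.

\begin{corollary}\label{classification}
An affine diffeomorphism of $G/\Gamma$ is stably ergodic if and only if it satisfies {\em (K)} and {\em (R)}. The same criterion holds for stability in the $C^r$ topology, $2\le r\le\infty$.
\end{corollary}

For two large classes of groups the eigenvalue condition can be dropped.

\begin{corollary}\label{classes}
Suppose that $\g=[\g,\g]$, for example that $G$ is semisimple, or that $G$ is solvable. Then an affine diffeomorphism of $G/\Gamma$ is stably ergodic if and only if it has the Kolmogorov property.
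\end{corollary}

For instance, let $\Gamma$ be an irreducible cocompact lattice in a semisimple group without compact factors. Then translation by $a$ is stably ergodic whenever $\Ad(a)$ has an eigenvalue off the unit circle, even if $a$ lies in a single factor. The corollary also covers ergodic automorphisms of nilmanifolds, and time-one maps of geodesic flows of closed hyperbolic surfaces lifted to flat $SU(2)$-bundles with dense holonomy. Replacing $SU(2)$ by a circle gives an elementary example with the opposite behavior.

\begin{proposition}\label{example}
There is a translation on a compact four-dimensional homogeneous space which has the Kolmogorov property and stays ergodic under all small left translations, but is not stably ergodic.
\end{proposition}

\section{Proofs}

\subsection{Proof of Proposition \ref{holonomy}.}
We consider stable holonomies. By transversality they are defined and continuous on center balls of a uniform radius $\rho$. Let $\A^n_z=Df^n|_{E^c(z)}\in GL(V)$. There are $\beta,\lambda\in(0,1)$ such that, uniformly in $f$, the map $z\mapsto\A^1_z$ is $\beta$-H\"older and $f^n$ contracts stable legs by $C\lambda^n$. Fix $\chi>0$ with $e^{5\chi}\le\lambda^{-\beta/4}$. For $f$ close to $f_0$ we have $\|\A^n_z\|\le Ce^{\chi|n|}$ for all $n\in\Z$.

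Put $\Pi_n(z)=(\A^n_{hz})^{-1}\A^n_z$. Then
$$\|\Pi_{n+1}(z)-\Pi_n(z)\|\le Ce^{2\chi n}\lambda^{\beta n}\,\dist(z,hz)^\beta,$$
so $\Pi_n$ converges uniformly to a continuous limit $\Pi$, and
\begin{equation}\label{tail}
\|\Pi(z)-\Pi_n(z)\|\le C\lambda^{\beta n/2}\,\dist(z,hz)^\beta,\qquad n\ge0.
\end{equation}

Let $s=\dist_c(z,z')$ be small. Replacing one factor at a time, we get
\begin{equation}\label{vary}
\|(\A^n_z)^{\pm1}-(\A^n_{z'})^{\pm1}\|\le Ce^{3\chi|n|}s^\beta,\qquad n\in\Z.
\end{equation}
Let $n$ be the least integer with $\lambda^n\le s^2$, so that $e^{5\chi n}\le Cs^{-\beta/2}$. By \eqref{taylor},
$$f^nz'-f^nz=\A^n_z(z'-z)+O(e^{3\chi n}s^{1+\beta}).$$
If $\sigma$ is a shortest center path from $z$ to $z'$, then the center path $f^nh\sigma$ stays within $Cs^2$ of $f^n\sigma$. Hence it lies in one local center leaf, and $f^nhz'-f^nhz=f^nz'-f^nz+O(s^2)$. Applying \eqref{taylor} and \eqref{vary} to $f^{-n}$ we obtain
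$$hz'-hz=\Pi_n(z)(z'-z)+O(e^{5\chi n}s^{1+\beta})=\Pi(z)(z'-z)+O(s^{1+\beta/2}).$$
Thus $h$ is $C^1$ with $Dh=\Pi$, and in particular it is uniformly Lipschitz. Now \eqref{tail} and \eqref{vary}, with the same $n$, give $\|\Pi(z)-\Pi(z')\|\le Cs^{\beta/2}$. Also $\|\Pi(x)-\Id\|\le C\delta^\beta$ by \eqref{tail} with $n=0$.

As $f\to f_0$, each $\Pi_n$ tends to $\Id$ uniformly, and hence so does $\Pi$. Taking the geometric mean of this uniform bound with each of the two H\"older bounds proves the proposition with $\alpha=\beta/4$. \qed

\subsection{Proof of Theorem \ref{transport}.}
First we record how scales change under inversion and composition.

\begin{lemma}\label{scale}
Let $\Lambda\ge1$.
\begin{itemize}
\item[(a)] If $g$ has scale $\ell$ at $x$ and $\|Dg(x)^{\pm1}\|\le\Lambda$, then its local inverse has scale $\ell/(C\Lambda^C)$ at $g(x)$.
\item[(b)] Let $g_i$ have scale $\ell$ at $x_{i-1}$ and let $x_i=g_i(x_{i-1})$, $1\le i\le n$. If all products of consecutive operators $Dg_i(x_{i-1})$ have norm at most $\Lambda$, then $g_n\circ\dots\circ g_1$ has scale $\ell/(Cn^{1/\alpha}\Lambda^C)$ at $x_0$.
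\end{itemize}
\end{lemma}

\begin{proof}
(a) In the charts at $x$ and $g(x)$, the derivative of $g$ is within $1/(4\Lambda)$ of $Dg(x)$ on the ball of radius $\ell/(C\Lambda^3)^{1/\alpha}$. The claim follows from the inverse function theorem and the identity $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$.

(b) If each $Dg_i(x_{i-1})$ is changed by at most $1/(2n\Lambda)$, then the consecutive products have norm at most $\Lambda(1+1/2n)^n\le2\Lambda$. By induction on $i$, this applies along the orbit of each point of the ball of radius $\ell/(Cn\Lambda^3)^{1/\alpha}$ at $x_0$. Replacing one factor at a time, we see that on half of this ball the derivative of the composition has H\"older constant at most $n(2\Lambda)^3\ell^{-\alpha}$.
\end{proof}

From now on $L$ is large and $t_*=L^{-2-1/\alpha}$. We call an admissible map $g$ a {\em near-translation of cost $m\ge1$ at $x$} if
$$g\text{ has scale }1/(mL)\text{ at }x\quad\text{and}\quad\|Dg(x)-\Id\|\le m/L.$$
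If also $g(x)\in B^c(x,t_*)$, we call $g$ a {\em loop} at $x$ with {\em weight} $g(x)-x$. By Proposition \ref{holonomy}, the holonomy along a leg of length at most $t_*$ has cost $1$. All costs below will be at most $L^{2/3}$, so that $(t_*mL)^\alpha\le1/L$. In this range Lemma \ref{scale}, the chain rule, \eqref{add}, and \eqref{taylor} give the following rules.

\begin{itemize}
\item[(N1)] If $g$ has cost $m$ at $x$ and $\dist_c(x,y)=\delta\le t_*$, then $g$ has cost $2m$ at $y$, and $g(y)-g(x)=y-x+O(m\delta/L)$. If $g$ is a loop, then also $g(y)-y=g(x)-x+O(m\delta/L)$.
\item[(N2)] If $g$ has cost $m$ at $x$, then $g^{-1}$ has cost $Cm$ at $g(x)$. A composition of $n$ near-translations of cost $m$, each applied within center distance $t_*$ of its base point, has cost $Cn^{1/\alpha}m$.
\item[(N3)] Let $g$ be a loop at $x$ of cost $m$ and weight $w$. Let $\phi$ be an admissible map or an iterate of $f$, of scale $1/(mL)$ at $x$, with $\|D\phi(x)^{\pm1}\|\le\Lambda$ and $4\Lambda|w|\le t_*$. Then $\phi g\phi^{-1}$ is a loop at $\phi(x)$ of cost $C\Lambda^Cm$ and weight $D\phi(x)w+O(\Lambda^2|w|/L)$.
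\end{itemize}
In (N3) we use that $f$ permutes accessibility classes and that $\|D\phi(gx)-D\phi(x)\|\le1/L$. Thus conjugation keeps the derivative very close to $\Id$, even though $D\phi$ itself need not be.

We say that {\em property $\bS(t,r,m)$} holds if, whenever $\dist(x,y)\le t$, there is a near-translation $g$ of cost $m$ at $x$ with $g(x)\in B^c(y,r)$. We use it in the range
\begin{equation}\label{range}
L^{1-J}\le t\le t_*/L,\qquad 0<r\le t^2,\qquad 1\le m\le L^{1/2}.
\end{equation}
The next two lemmas hold for all sufficiently large $L$ and all $f$ in a neighborhood of $f_0$ which does not depend on $L$. The first one fixes $J$.

\begin{lemma}\label{start}
There is $J=J(\alpha,d)$ such that $\bT(L,1/10)$ implies $\bS(t,t^2,L^{1/4})$ for some $t$ as in \eqref{range}.
\end{lemma}

\begin{lemma}\label{refine}
Assume {\em (R)}. For every $\eta\in(0,1)$ there are $Q\ge2$ and $\e_0\in(0,1/10]$ such that, in the range \eqref{range}, properties $\bT(L,\e_0)$ and $\bS(t,r,m)$ imply $\bS(t,r/Q,Q^\eta m)$.
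\end{lemma}

We deduce the theorem. Take $\eta=1/(10J)$ and assume, as we may, that $\e\le\e_0$. Suppose that $\bT(L,\e')$ holds with $\e'\le\e$. We apply Lemma \ref{start}, and then Lemma \ref{refine} repeatedly until $r\le L^{-2J}$. The cost is multiplied by at most $(QL^{2J})^\eta\le L^{1/4}$. So we stay in the range \eqref{range} and obtain $\bS(t,L^{-2J},L^{1/2})$.

Given $x$ and $y$, we move $x$ into $B^c(y,L^{-J})$ by a map from $\bT(L,\e')$, and then into $B^c(y,L^{-2J})$ by a near-translation of cost $L^{1/2}$. The composition has scale $L^{-3/2}/C\ge L^{-2}$. Therefore
\begin{equation}\label{step}
\bT(L,\e')\ \Longrightarrow\ \bT(L^2,\,\e'+2L^{-1/2}).
\end{equation}
Fix $L_0$ so large that \eqref{step} is valid for $L\ge L_0$ and $\sum_{i\ge0}2L_0^{-2^{i-1}}\le\e/2$. It remains to check $\bT(L_0,\e/2)$ for $f$ close to $f_0$.

Let $\delta>0$. By (K) and compactness of $M\times M$, there is $N$ such that from any point one can get within $\delta$ of any other by a polygon with at most $N$ stable and unstable sides, each of length at most $\rho/2$. We take an $f$-copy and add two short legs using (P). If $\delta$ is small and $f$ is close to $f_0$, this gives an $su$-path from $x$ to $B^c(y,L_0^{-J})$ with at most $N+2$ legs. Now we choose $c$ in Proposition \ref{holonomy} small in terms of $N$ and $\e$. Then the composition of the holonomies along the path has scale $\rho/2\ge1/L_0$, and its derivative is within $\e/2$ of $\Id$.

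Thus the theorem follows from Lemmas \ref{start} and \ref{refine}, which we now prove.

\begin{proof}[Proof of Lemma \ref{start}]
Let
$$\gamma=\frac{\alpha}{5(d+2)},\qquad j_0=\Big\lceil\frac{3+1/\alpha}{\gamma}\Big\rceil,\qquad b=\Big\lceil\frac{2(d^2+1)}{\gamma}\Big\rceil,\qquad J=3^{b+1}j_0+1,$$
and let $q=\lceil L^\gamma\rceil$. Fix $o\in M$, and in the center chart at $o$ take a cube of side $q^{-j_0}$ with a vertex at $o$. For each $z$ in the cube let $g_z$ be a map given by $\bT(L,1/10)$ for the pair $(o,z)$. The possible values of $Dg_z(o)$ are covered by $L^{d^2+1}$ sets of diameter $1/L$. Hence there is a subset $Y$ of the cube, of relative outer measure at least $L^{-d^2-1}$, on which $Dg_z(o)$ varies by at most $1/L$.

For $j\ge j_0$ we divide the cube into cubes of side $q^{-j}$. We call $j$ {\em good} if one of them contains points $z_0,\dots,z_d\in Y$ such that each $z_i$ with $i\ge1$ is at distance at least $q^{-j-1}$ from the affine span of its predecessors. If $j$ is not good, then in each of these cubes $Y$ lies within $q^{-j-1}$ of a hyperplane. In that case the total volume of the cubes meeting $Y$ is multiplied by at most $C/q\le L^{-\gamma/2}$ when we pass from $j$ to $j+1$. So at most $b$ indices are not good. It follows that for some $j_1=3^ij_0$, $0\le i\le b$, all $j$ in $(j_1,3j_1]$ are good. We put $t=q^{-j_1}$. It satisfies \eqref{range}, and $L^{-J}\le q^{-j}/L$ for all these $j$.

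Fix such a $j$ and any $x\in M$. The maps $g_{z_i}g_{z_0}^{-1}$, $1\le i\le d$, are loops of cost $C$ at $g_{z_0}(o)$. We conjugate them by one map given by $\bT(L,1/10)$ for the pair $(g_{z_0}(o),x)$, and then move the base point to $x$. By (N3) and (N1) we obtain loops $u_i$ at $x$ of cost $C$ with weights
$$w_i=E(z_i-z_0)+O(q^{-j}/L),\qquad\text{where }\ \|E-\Id\|\le1/10.$$
The matrix with columns $q^jw_i$ has norm at most $C$ and determinant at least $q^{-d}/C$ in absolute value. Therefore, if $y\in B^c(x,q^{-j+3/2})$, there are integers $k_i$ with $\sum|k_i|\le q^{d+2}$ and $y-x=\sum k_iw_i+O(q^{-j})$. By (N1) and (N2), the composition $u_1^{k_1}\cdots u_d^{k_d}$ has cost $Cq^{(d+2)/\alpha}\le CL^{1/5}$ and weight
$$\sum k_iw_i+O(q^{2d+4}q^{-j}/L)=y-x+O(q^{-j}).$$
Hence it takes $x$ into $B^c(y,q^{-j+1/2})$.

Now let $\dist(x,y)\le t$. By (P), two holonomies of cost $1$ take $x$ into $B^c(y,Ct)$. Then we apply the preceding construction for $j=j_1+1,\dots,3j_1$ in turn. The final point is within $q^{-3j_1+1/2}\le t^2$ of $y$. The number of steps is bounded, so the total cost is at most $CL^{1/5}\le L^{1/4}$.
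\end{proof}

For Lemma \ref{refine} we need two further lemmas. Assume $\bS(t,r,m)$ in the range \eqref{range}. Let $C_1$ be such that, by (N2), a composition of at most three near-translations of cost $m$ or their inverses has cost $C_1m$. We collect the rescaled weights of loops at all points:
$$\Omega=\{(g(x)-x)/r:\ x\in M,\ g\text{ has cost }C_1m\text{ at }x,\ g(x)\in B^c(x,10r)\}.$$
We write $\langle s\rangle$ for the distance from $s\in\R$ to $\Z$. The next lemma is the approximate counterpart of the construction in \cite[Theorem 4.7]{KS}.

\begin{lemma}\label{character}
There are $\tau_1\in(0,1/4]$ and $C_2$, depending only on $f_0$, with the following property. Let $0<\tau\le\tau_1$ and $N\ge1$. Suppose that $L$ is large and $f$ is close to $f_0$, both in terms of $\tau$ and $N$. If $\xi\in V^*$ satisfies $\|\xi\|\le N$ and $\langle\xi(v)\rangle\le\tau$ for all $v\in\Omega$, then
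\begin{itemize}
\item[(a)] $\|\xi|_{V_0}\|\le C_2\tau$;
\item[(b)] either $\|\xi\|\le\tau$ or $\|\xi\|>1/12$.
\end{itemize}
\end{lemma}

\begin{proof}
(b) Take $v$ with $|v|=4$ and $\xi(v)=4\|\xi\|$. By $\bS(t,r,m)$ there is $v'\in\Omega$ with $|v'-v|\le2$. If $\|\xi\|\le1/12$, then $2\|\xi\|\le\xi(v')\le1/2$, and so $2\|\xi\|\le\langle\xi(v')\rangle\le\tau$.

(a) For each pair with $\dist(x,y)\le t$ choose a map $g_{xy}$ given by $\bS(t,r,m)$ and put
$$\theta(x,y)=\xi\big(y-g_{xy}(x)\big)/r\ \in\R/\Z.$$
We claim that, whenever the terms are defined,
\begin{align}
\theta(x,y)+\theta(y,z)-\theta(x,z)&=O(\tau),\label{th1}\\
\theta(x,y)-\xi(y-x)/r&=O(\tau)\quad\text{if }y\in B^c(x,r),\label{th2}\\
\theta(x,y)&=O(\tau)\quad\text{if a leg of length}\le t\text{ joins }x\text{ to }y.\label{th3}
\end{align}
Indeed, consider the loops $g_{xz}^{-1}g_{yz}g_{xy}$, $\,g_{xy}$, and $h_{x,y}^{-1}g_{xy}$ respectively. Each has a weight $rv$ with $v\in\Omega$. By (N1) and \eqref{add}, the corresponding left side equals $-\xi(v)+O(NL^{-1/2})$, and we may assume that $NL^{-1/2}\le\tau$.

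Next we lift $\theta$ to $\R$. Let $r'=\tau r/N$. By (P) and the three estimates, $\theta(y,y')=O(\tau)$ if $\dist(y,y')\le r'$. So $\theta(x,y)$ changes by $O(\tau)$ when $y$ moves by at most $r'$. The ball of radius $t$ at $x$ in $M$ is convex. Hence, if $\tau_1$ is small, $\theta(x,\cdot)$ has a real-valued lift $\Theta(x,\cdot)$ on this ball with the same property and with $\Theta(x,x)=O(\tau)$.

The estimates \eqref{th1}--\eqref{th3} hold for $\Theta$ in $\R$, the first one for triples of diameter at most $t/2$. To see this, move $z$ to $y$ along a geodesic in \eqref{th1}, and move $y$ to $x$ along the leaf in \eqref{th2} and \eqref{th3}, in steps shorter than $r'$. The left side always lies within $O(\tau)$ of an integer, changes by $O(\tau)$ at each step, and is $O(\tau)$ at the end. So this integer is zero throughout.

Fix a small convex open ball $B\subset M$. Let $\sigma$ be a closed path in $B$ of bounded length, made of a bounded number of stable, unstable, and center paths of $f$. Let $p(\sigma)\in V$ be the integral of $\omega$ over its center parts. We subdivide $\sigma$ by $O(1/t)$ points $x_i$, including its corners, into pieces of length at most $t/10$. A stable or unstable piece has $\Theta(x_i,x_{i+1})=O(\tau)$. A center piece can be cut further into $O(t/r)$ parts of length at most $r$. By \eqref{th1}, \eqref{th2}, and $Nr\le\tau$, for such a piece
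$$\Theta(x_i,x_{i+1})=\frac1r\int_{x_i}^{x_{i+1}}\xi\circ\omega+O(\tau t/r).$$
Thus $\sum_i\Theta(x_i,x_{i+1})=\xi(p(\sigma))/r+O(\tau/r)$. On the other hand, coning to the center of $B$ fills the cycle $(x_i)$ by $O(t^{-2})$ triangles of diameter at most $t/2$. By \eqref{th1}, which also gives $\Theta(x,y)+\Theta(y,x)=O(\tau)$, the same sum is $O(\tau/t^2)$. Since $r\le t^2$, we conclude that
\begin{equation}\label{period}
\xi(p(\sigma))=O(\tau).
\end{equation}

Finally, consider closed polygons $\sigma$ in $B$, and define $p(\sigma)$ in the same way. Suppose that $\zeta\in V^*$ vanishes on all these vectors. Then integration of $\zeta\circ\omega$ along polygons defines a function on $B$. Near any point $x$, this function is affine in the coordinates $\exp(X^s)\exp(X^c)\exp(X^u)x$. So it is smooth, and its differential is $\zeta\circ\omega$. This invariant form is therefore closed, that is, $\zeta\circ\omega$ vanishes on $[\g,\g]$.

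It follows that there are finitely many closed polygons $\sigma_1,\dots,\sigma_l$ in $B$, depending only on $f_0$, such that the span of the $p(\sigma_i)$ contains $V_0$. We take their $f$-copies, close them up using (P), and apply \eqref{period}. If $f$ is close to $f_0$, this changes each $p(\sigma_i)$ by at most $\tau/N$. Hence $\xi(p(\sigma_i))=O(\tau)$ for all $i$, which proves (a).
\end{proof}

The absence of characters is converted into density by a version of Bogolyubov's argument, cf. \cite[Chapter 4]{TV}.

\begin{lemma}\label{sums}
Let $Q$ be large and $Q^{-1/2}\le\tau\le1/4$. Let $\Sigma=-\Sigma\subset V$ be a compact set which contains the ball of radius $Q^{-2}$ and lies in the ball of radius $Q$, both centered at $0$. Suppose that every $\xi\in V^*$ with $\langle\xi(v)\rangle\le\tau$ for all $v\in\Sigma$ satisfies $\|\xi\|\le1/12$. Then every $w\in V$ with $|w|\le2$ is a sum of at most $C\tau^{-1}\log^2Q$ elements of $\Sigma$.
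\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the $j$-fold sum of $\Sigma$. For $j\le Q$ the volumes satisfy $|\Sigma_j|\le Q^{4d}|\Sigma_1|$. So there is $j\le C\tau^{-1}\log Q<Q$ with $|\Sigma_{j+1}|\le(1+\tau)|\Sigma_j|$. Let $F$ be the indicator function of $\Sigma_j$ divided by $|\Sigma_j|$. Its Fourier transform is real, and $\|F\|_2^2\le CQ^{2d}$.

For $v\in\Sigma$ both $\Sigma_j$ and $\Sigma_j+v$ lie in $\Sigma_{j+1}$, so $\|F(\cdot-v)-F\|_1\le2\tau$. Hence, if $|\hat F(\xi)|\ge1/2$, then
$$4\langle\xi(v)\rangle\le|e^{2\pi i\xi(v)}-1|\le4\tau\qquad\text{for all }v\in\Sigma.$$
For such $\xi$ we have $\|\xi\|\le1/12$, and so $\cos2\pi\xi(w)\ge1/2$. Also $\hat F(\xi)\ge3/4$ if $\|\xi\|\le Q^{-2}/12$. Therefore the $2k$-fold convolution satisfies
$$F^{*2k}(w)=\int\hat F(\xi)^{2k}\cos2\pi\xi(w)\,d\xi\ \ge\ C^{-1}Q^{-2d}(3/4)^{2k}-CQ^{2d}\,2^{-2k}.$$
This is positive for some $k\le C\log Q$, and then $w\in\Sigma_{2kj}$.
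\end{proof}

\begin{proof}[Proof of Lemma \ref{refine}]
In this proof $A$ denotes its restriction to $V$. Let $\nu=8/(\alpha\eta)$. The eigenvalues of $A$ lie on the unit circle, so there is $n\ge1$ such that $U=A^n-\Id$ has spectral radius less than $2^{-\nu}$. The space $V/V_0$ embeds equivariantly in $\g/[\g,\g]$, so $U$ is invertible on it by (R). Thus $V=UV+V_0$, and there is $C_U$ with
\begin{equation}\label{U}
\|\zeta\|\le C_U\big(\|\zeta\circ U\|+\|\zeta|_{V_0}\|\big)\qquad\text{for all }\zeta\in V^*.
\end{equation}
Fix $\tau_0\le\tau_1$ with $C_U(1+C_2)\tau_0\le1/12$. Next we take $Q$ large in terms of these constants and put
$$k=\lceil3\nu^{-1}\log_2Q\rceil,\qquad\tau=2^{-k}\tau_0,\qquad\Lambda=2\max_{|j|\le nk}\|A^j\|.$$
Then $\|U^k\|\le Q^{-3}$ and $2^k\le2Q^{3\alpha\eta/8}$, and $\Lambda\le C(nk)^d$ is bounded by a power of $\log Q$. Only after $Q$ is fixed do we choose $\e_0$ small, $f$ close to $f_0$, and $L$ large.

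Let $\Sigma$ be the closure of the union of the sets $\pm A^{j}\Omega$, $0\le j\le nk$, and the ball of radius $Q^{-2}$. We check the hypothesis of Lemma \ref{sums}. Suppose that $\langle\xi(v)\rangle\le\tau$ on $\Sigma$. Since $\Sigma$ contains the ball, $\|\xi\|\le Q^2$. By the binomial formula, the functionals $\xi_i=\xi\circ U^i$, $0\le i\le k$, satisfy $\langle\xi_i(v)\rangle\le2^i\tau\le\tau_0$ on $\Omega$. So Lemma \ref{character} applies to them, with $\tau_0$ and $N=Q^2\sup_i\|U^i\|$. We have $\|\xi_k\|\le1/Q\le1/12$. If $\|\xi_i\|\le1/12$ and $i\ge1$, then $\|\xi_i\|\le\tau_0$ by part (b), and \eqref{U} and part (a) give
$$\|\xi_{i-1}\|\le C_U(\tau_0+C_2\tau_0)\le1/12.$$
By descending induction, $\|\xi\|\le1/12$. Hence every $w$ with $|w|\le2$ is a sum of at most $C\tau^{-1}\log^2Q\le Q^{\alpha\eta/2}$ elements of $\Sigma$.

Next we realize these elements by loops at a given point $y$. Let $rv$ be the weight of a loop at $x$ as in the definition of $\Omega$, and let $0\le j\le nk$. We conjugate this loop three times. The first conjugation is by $f^j$. The second is by a map from $\bT(L,\e_0)$ taking $f^jx$ into $B^c(y,L^{-J})$. The third is by a map from $\bS(t,r,m)$ taking the resulting point into $B^c(y,r)$. The derivatives of these maps are as close as we wish to $A^j$, $\Id$, and $\Id$ respectively. By (N3) and (N1) we obtain a loop at $y$ of cost $C\Lambda^Cm$ whose weight is within $rQ^{-2}$ of $rA^jv$. Its inverse realizes $-A^jv$, and the identity serves for the vectors of the small ball. So for every $v\in\Sigma$ there is a loop at $y$ of cost $C\Lambda^Cm$ and weight $rv+O(rQ^{-2})$.

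Now let $\dist(x,y)\le t$, let $g$ be given by $\bS(t,r,m)$, and put $w=(y-g(x))/r$. We write $w$ as a sum of at most $Q^{\alpha\eta/2}$ elements of $\Sigma$ and follow $g$ by the corresponding loops at $y$. All intermediate points are within $Qr$ of $y$. So by (N1) each loop moves the current point by its weight, up to an error $O(Qr\Lambda^CL^{-1/2})$, which is less than $rQ^{-2}$ for large $L$. The final point is therefore within $CQ^{\alpha\eta/2-2}\,r\le r/Q$ of $y$. By (N2) the cost of the composition is at most $CQ^{\eta/2}\Lambda^Cm\le Q^\eta m$.
\end{proof}

\subsection{Proof of Theorem \ref{stable}.}
If $V=0$, then $f$ is Anosov and the statement is classical. Otherwise we apply Theorem \ref{transport} with $\e=1/10$. It shows at once that all accessibility classes are dense.

Let $X$ be a measurable union of accessibility classes with positive volume. Then $X$ contains a compact subset of a center leaf with positive leaf volume. Indeed, take a compact subset of $X$ of positive volume in a small ball, and project it along $W^s$ to a local leaf of $W^{cu}$. The image is a compact subset of $X$, and it has positive leaf volume by absolute continuity of $W^s$ \cite{Pe}. Then project it along $W^u$ to a local center leaf. The volume is again positive, since for a $C^2$ center bunched dynamically coherent map, $W^u$ is a $C^1$ foliation of each leaf of $W^{cu}$ \cite[Theorem B]{PSW}.

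Suppose that both $X$ and $M\setminus X$ have positive volume. Let $X_1\subset X$ and $X_2\subset M\setminus X$ be compact sets as above, and let $x_1$, $x_2$ be their Lebesgue density points in the respective center leaves. For arbitrarily large $L$, take a map $g$ given by $\bT(L,1/10)$ for the pair $(x_1,x_2)$, and put $r=L^{-J}$. On $B^c(x_1,r)$ we have $\|Dg-\Id\|\le1/5$. So $g$ is injective there, and $g(X_1\cap B^c(x_1,r))$ is a subset of $B^c(x_2,3r)$ of volume at least $r^d/C$. This set lies in $X$ because $g$ is admissible, and so it misses $X_2$. For small $r$ this contradicts the choice of $x_2$.

Thus $f$ is essentially accessible, and the last statement follows from Theorem \ref{BW}. \qed

\subsection{Proof of Theorem \ref{unstable}.}
We approximate closed invariant forms by forms with rational periods, as in Tischler's theorem \cite{Ti}. To preserve volume, we perturb only along the solvable radical $P$ of $G$. Let $\p$ be its Lie algebra.

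\begin{lemma}\label{structure}
Assume that {\em (K)} holds and {\em (R)} fails. Then the image of $\Gamma$ in $G/P$ is discrete. There are a vector space $Z\ne0$, a homomorphism $\pi:G\to Z$ with $\pi(P)=Z$, and $\bar A\in GL(Z)$ of finite order, such that $\pi\circ\Phi=\bar A\circ\pi$ and $\pi(\Gamma\cap P)$ is a lattice in $Z$.
\end{lemma}

\begin{proof}
We start with Furstenberg's argument for Borel density \cite{F}. Consider a representation of $G$ obtained from $\Ad$ by taking subquotients, duals, and exterior powers. The elements of $\exp\g^s\cup\exp\g^u$ act in it unipotently. If $\Gamma$ fixes a line, then $\mu$ projects to a $G$-invariant probability measure on the projective space whose support contains this line. Recurrent points of a unipotent projective map are fixed, so $H$ fixes the line pointwise. By (K), it follows that $\Gamma$-invariant vectors and subspaces in these representations are $G$-invariant.

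By Auslander's theorem \cite[Theorem 8.24]{R}, the identity component of $\overline{P\Gamma}$ is solvable. Its Lie algebra is $\Gamma$-invariant, hence an ideal, hence equal to $\p$. So the image of $\Gamma$ in $G/P$ is discrete, and $\Gamma\cap P$ is a cocompact lattice in $P$. Let $\n$ be the nilradical of $\p$. We have $[\g,\p]\subset\n$, and $\g/[\g,\g]=\p/[\g,\p]$ by the Levi decomposition.

Suppose that $\n\ne\p$. We take $Z=\p/\n$, which is a quotient of $\g/[\g,\g]$. By Mostow's theorem \cite[Chapter III]{R}, a lattice in a connected solvable group meets the nilradical in a lattice. So the image of $\Gamma\cap P$ in $Z$ is a lattice. The map $D\Phi$ permutes the finitely many weights of the adjoint representation of $\p$, whose common kernel is $\n$. Hence it has finite order on $Z$.

Suppose now that $\n=\p$. By Malcev's theory \cite[Chapter II]{R}, the image of $\Gamma\cap P$ in $\p/[\p,\p]$ is a lattice. It is preserved by $D\Phi$ and $\Ad\,\Gamma$. By the first paragraph, $\Gamma$ and $G$ fix the same functionals on this space. So the image of $[\g,\p]$ is the sum of the images of $\Ad\,\gamma-\Id$, $\gamma\in\Gamma$, and is a rational subspace. Thus $\Gamma\cap P$ projects to an $A$-invariant lattice in $\g/[\g,\g]$. As (R) fails, for some $q\ge1$ the image of $A^q-\Id$ is a proper rational subspace of $\g/[\g,\g]$. We let $Z$ be the quotient by it.

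In both cases the map $\g\to Z$ integrates to $\pi$, since $G$ is simply connected.
\end{proof}

Consider the homomorphisms $c:\Gamma\to Z$ which satisfy $c\circ\Phi=\bar A\circ c$ and agree with $\pi$ on $\Gamma\cap P$. Since $\Gamma$ is finitely generated, they form a finite-dimensional affine space. It contains $\pi|_\Gamma$, and it is defined by equations which are rational with respect to the lattice $\pi(\Gamma\cap P)$. So we can choose a rational point $c$ in it arbitrarily close to $\pi|_\Gamma$. Then $\Delta=c(\Gamma)$ is an $\bar A$-invariant lattice in $Z$.

The difference $c-\pi|_\Gamma$ factors through the image of $\Gamma$ in $G/P$, which is discrete and cocompact. Hence there is a smooth function $u:G\to Z$, constant on cosets of $P$, such that
$$u(x\gamma)=u(x)+c(\gamma)-\pi(\gamma)\qquad\text{for all }\gamma\in\Gamma.$$
Choosing such functions for a basis, we can make $u$ depend linearly on $c-\pi|_\Gamma$. Let $F_0(x)=a\Phi(x)$ and $w=u-\bar A\circ u\circ F_0^{-1}$. The function $w$ is right $\Gamma$-invariant and constant on cosets of $P$. It tends to $0$ in $C^\infty(M)$ as $c\to\pi|_\Gamma$.

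Fix a linear map $s:Z\to\p$ with $D\pi\circ s=\Id$. Take a small $z\in Z$ such that $\pi(a)+z$ is rational with respect to $\Delta$, and define
$$\psi(x)=\exp\big(s(z-w(x))\big)\,x,\qquad F=\psi\circ F_0.$$
The map $\psi$ commutes with the right action of $\Gamma$. On each coset of $P$ it is a left translation by an element of $P$, so it is a diffeomorphism preserving Haar measure. Thus $F$ induces a $\mu$-preserving diffeomorphism $f$ of $M$, as $C^\infty$ close to $f_0$ as we wish.

The map $\pi'=\pi+u$ satisfies $\pi'(x\gamma)=\pi'(x)+c(\gamma)$, and it is onto $Z$ on each coset of $P$. So it induces a continuous surjection $M\to Z/\Delta$. Moreover,
$$\pi'(Fx)=z-w(F_0x)+\pi(F_0x)+u(F_0x)=\bar A\,\pi'(x)+\pi(a)+z.$$
Hence $f$ is semiconjugate to an affine map of the torus $Z/\Delta$, which has finite order because $\bar A$ does and $\pi(a)+z$ is rational. This map has non-constant continuous invariant functions, and therefore so does $f$. \qed

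\subsection{Proof of Corollary \ref{classes}.}
By Corollary \ref{classification} and Theorem \ref{Starkov}, it suffices to show that (K) implies (R). This is trivial if $\g=[\g,\g]$. Let $G$ be solvable, and suppose that (K) holds and (R) fails. Then $P=G$, and $\pi(\Gamma)$ is a lattice in $Z\ne0$ by Lemma \ref{structure}. Since $\bar A$ has finite order, $D\pi$ vanishes on $\g^s$ and $\g^u$, and so $\pi(H)=0$. Thus $\pi(H\Gamma)$ is not dense in $Z$, contrary to (K). \qed

\subsection{Proof of Proposition \ref{example}.}
Let $G_1$ be the universal cover of $PSL(2,\R)$, and let $\Gamma_1\subset G_1$ be the preimage of the fundamental group of a closed hyperbolic surface. Take a surjective homomorphism $\chi:\Gamma_1\to\Z$ and set
$$G=G_1\times\R,\qquad\Gamma=\{(\gamma,\,\sqrt2\,\chi(\gamma)+n):\ \gamma\in\Gamma_1,\ n\in\Z\}.$$
Then $G/\Gamma$ is a flat circle bundle over the unit tangent bundle of the surface. Let $f_0$ be the translation by $(a_1,0)$, where $a_1$ gives the time-one map of the geodesic flow. Here $H=G_1\times\{0\}$, and $H\Gamma=G_1\times(\Z+\sqrt2\,\Z)$ is dense. By Theorem \ref{Starkov}, $f_0$ has the Kolmogorov property and stays ergodic under small left translations. On the other hand, $A$ is the identity on $\g/[\g,\g]=\R$, so $f_0$ is not stably ergodic by Theorem \ref{unstable}. \qed

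\end{document}
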